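\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\newcommand{\x}{\times}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}

\numberwithin{equation}{section}

\begin{document}
\title{A smooth closing lemma for symmetric periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetric periodic points of a reversible map lie on its symmetry lines. We show that for a $C^\infty$-generic area preserving reversible map of a compact surface they accumulate at every point of these lines. This follows from a strong and quantitative closing lemma: pushing the map by a nonnegative Hamiltonian near a point of the fixed locus creates a symmetric periodic orbit through the support, with period at most inversely proportional to the size of the push. The proof combines an area count with relative non-squeezing and uses no Floer homology. We deduce the corresponding density theorem for reversible Reeb flows on all closed three-manifolds, and in particular for brake orbits on star-shaped hypersurfaces in $\R^4$.
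\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results and applications}

Since Birkhoff's work on the restricted three-body problem \cite{Bir15}, periodic orbits of reversible systems have been found by intersecting the fixed locus of the symmetry with its own iterates, see also \cite{Dev76}. The orbits found in this way are the symmetric ones. Kang \cite{Kan18} proved that an area preserving reversible map of the annulus has infinitely many of them as soon as it has one periodic point. The present paper asks where they lie. Poincar\'e expected periodic orbits to approximate every motion of a typical conservative system, and we prove the counterpart of this for symmetric orbits in the $C^\infty$ topology.\\[-1.5ex]

Let $(\Sigma,\om)$ be a connected surface without boundary, of finite topological type, with an area form of finite total area $A$. Closed surfaces and the interiors of compact surfaces are examples. All maps are smooth. A {\bf reflection} is an involution $\rho$ of $\Sigma$ with $\rho^*\om=-\om$. Its fixed locus $L=\Fix\rho$ is a properly embedded one-dimensional submanifold. A {\bf reversible map} is a diffeomorphism $f$ with
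$$
f^*\om=\om,\qquad \rho f\rho=f^{-1}.
$$
A periodic point is {\bf symmetric} if its orbit is $\rho$-invariant. Each $f^k\rho$ is again a reflection, and the sets $\Fix(f^k\rho)$, $k\in\Z$, are the {\bf symmetry lines} of $f$. Every symmetric periodic point lies on one of them.

Let $H$ be a compactly supported function with $H\circ\rho=H$, and let $\phi^t$ be its Hamiltonian flow. Then $\rho\phi^t\rho=\phi^{-t}$, so the maps
\begin{equation}\label{eq:ft}
f_t=\phi^t f\phi^t
\end{equation}
are reversible. A {\bf standard disk} of area $\nu$ is the image $N\subset\Sigma$ of an open round disk of area $\nu$, centered at $0\in\C$, under a symplectic embedding for which the preimage of $L$ is the real diameter. Every point of $L$ is the center of small standard disks.

One situation has to be set aside. We say that $f$ is {\bf drifting} along a component $L_0$ of $L$ if $L_0$ is a circle whose iterates are pairwise disjoint. This happens only on the torus (Lemma \ref{lem:drift}), and an arbitrarily small change of the flux removes it.

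\begin{Thm}\label{thm:closing}
Let $f$ be a reversible map, and let $L_0$ be a component of $L$ along which $f$ is not drifting. There is an integer $n_0$ with the following property. Let $N$ be a standard disk of area $\nu$ centered on $L_0$, and let $H\geq0$ be a compactly supported $\rho$-invariant function with $H\geq\delta>0$ on $N$. Then for some $t\in[0,1]$ the map $f_t$ has a symmetric periodic point in $\supp H$ of period at most
$$
\max\Big\{4n_0,\ \frac{8A}{\min\{\nu,2\delta\}}\Big\}.
$$
If $\Sigma\setminus L$ consists of two open disks, one can take $n_0=1$.
\end{Thm}

The last sentence covers the sphere, and the disk and the annulus with the reflection considered in \cite{Kan18}. Nothing is assumed about the behavior of $f$ at the ends of $\Sigma$ and, apart from the drifting case, nothing about its isotopy class or flux. Since $H$ may be replaced by $\varepsilon H$, the perturbation can be made arbitrarily $C^\infty$-small.

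The order of the bound cannot be improved as $\nu=2\delta\to0$. For a rotation of the annulus by a badly approximable angle, a strip of area $\nu$ around $L_0$ is disjoint from its first $c/\nu$ iterates, with $c>0$ independent of $\nu$. No perturbation in that strip creates a shorter periodic orbit.

\begin{Thm}\label{thm:generic}
Fix a compact connected surface, possibly with boundary, with an area form and a reflection $\rho$. For $f$ in a residual subset of the space of reversible maps with the $C^\infty$ topology,
$$
\overline{\{\text{symmetric periodic points of } f\}}\;=\;\overline{\bigcup_{k\in\Z}\Fix(f^k\rho)}.
$$
\end{Thm}

This is the largest set in which symmetric periodic points could be dense. It can be robustly smaller than the surface, because by KAM theory a non-symmetric elliptic periodic orbit with nonzero twist has invariant neighborhoods which miss all symmetry lines. Note that both theorems produce symmetric orbits which pass through a given open set. We do not claim that these orbits meet $L$ inside that set.

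Without the requirement of symmetry, the $C^\infty$ closing lemma is due to Irie \cite{Iri15} for three-dimensional Reeb flows and to Asaoka and Irie \cite{AI16} for Hamiltonian surface diffeomorphisms. It was extended to area preserving maps in \cite{CPZ21,EH21}, and quantitative versions are in \cite{EH21,Hut22}. These proofs detect an orbit through the change of a spectral invariant. In a reversible system a mirror pair of non-symmetric orbits can account for this change, so they do not show that the new orbit is symmetric. Nor can one simply move $L$ onto a nearby periodic orbit, since this destroys reversibility. Within the reversible class, a $C^1$ closing lemma was proved by Bessa and Rodrigues \cite{BR14}, and other generic properties were studied in \cite{Dev76,BCR14}. We are not aware of an earlier closing lemma for symmetric orbits in the $C^r$ topology for any $r\geq2$.

Our proof has two steps. Suppose that no symmetric orbit appears. The curves $f^k(L)$, $|k|\leq n$, cut $\Sigma$ into cells, and we first show that a cell bordering $L\cap N$ is a disk of area at most $A/(n+1)$. This is an area count in the spirit of \cite{Kan18}. We then suspend the motion of these curves under $f_t$ to Lagrangian surfaces in $\Sigma\x\R^2$, where relative non-squeezing in the sense of Barraud and Cornea \cite{BC07} bounds the same area from below. The idea that a holomorphic curve of small area obstructs a positive perturbation comes from the spectral gap arguments of \cite{EH21,Hut22}.

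\subsection{Applications to symmetric periodic orbits}

A {\bf real contact manifold} is a closed connected three-manifold $M$ with a contact form $\lambda$ and an involution $\rho$ such that $\rho^*\lambda=-\lambda$. The involution reverses the Reeb flow, and $\Lambda=\Fix\rho$ is a Legendrian link. A closed Reeb orbit is {\bf symmetric} if it is $\rho$-invariant, or equivalently if it meets $\Lambda$. The following is the symmetric counterpart of Irie's density theorem.

\begin{Thm}\label{thm:reeb}
Let $(M,\lambda,\rho)$ be a real contact manifold. For $h$ in a residual subset of the space of smooth $\rho$-invariant functions, the symmetric closed Reeb orbits of $e^h\lambda$ are dense in the union of all Reeb trajectories through $\Lambda$. In particular their closure contains $\Lambda$.
\end{Thm}

No convexity is needed, in contrast with the construction of invariant global surfaces of section in \cite{FK16}. We obtain invariant sections by symmetrizing the Birkhoff sections of Contreras and Mazzucchelli \cite{CM22}. The existence of infinitely many Reeb chords in the presence of a Birkhoff section was shown by Colin, Hryniewicz and Rechtman \cite{CHR25}.

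The symmetric orbits of the involution $(q,p)\mapsto(q,-p)$ of $\R^4$ are called brake orbits. Applying Theorem \ref{thm:reeb} to the standard contact form on $S^3$ gives the following.

\begin{Cor}
On a $C^\infty$-generic star-shaped hypersurface in $\R^4$ invariant under $(q,p)\mapsto(q,-p)$, the closure of the union of the brake orbits contains every point with $p=0$.
\end{Cor}

\subsection{Questions}

It would be interesting to know whether, generically, the symmetric periodic points lying on $L$ are dense in $L$. We also do not know whether Theorem \ref{thm:closing} holds for drifting maps when $H$ is supported in a small disk. Finally, area preservation enters both steps of our proof. Is there a smooth closing lemma at the non-wandering points of $L$ without it?

\section{Symmetry lines and cells}

We fix a reversible map $f$ and put
$$
W_k=f^k(L)=\Fix(f^{2k}\rho),\qquad k\in\Z.
$$
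Thus $\rho(W_k)=W_{-k}$. Near each point of $L$, the reflection exchanges the two sides of $L$. The first lemma is classical, compare \cite[Section 2]{Kan18}.

\begin{Lemma}\label{lem:crossing}
A point $z\in W_k\cap W_l$ with $k\neq l$ is a symmetric periodic point whose period divides $2|k-l|$.
\end{Lemma}
\begin{proof}
We have $f^{-2k}(z)=\rho(z)=f^{-2l}(z)$.
\end{proof}

\begin{Lemma}\label{lem:sphere}
If a component of $L$ is a contractible circle, then $\Sigma$ is a sphere. If $\Sigma$ is a sphere and $L\neq\emptyset$, then $L$ is a single circle and any two of the curves $W_k$ intersect.
\end{Lemma}
\begin{proof}
If a circle in $L$ bounds a disk $\Delta$, then $\rho(\Delta)$ is a disk bounded by the same circle and lying on its other side. Hence $\Sigma=\Delta\cup\rho(\Delta)$ is a sphere, $L=\p\Delta$, and $L$ bisects the area. Two circles which bisect the area of a sphere cannot be disjoint.
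\end{proof}

Since $\Sigma$ has finite type, there is a maximal number $b$ of disjoint, pairwise non-isotopic, non-contractible simple closed curves in $\Sigma$. Recall that two disjoint isotopic non-contractible simple closed curves bound an annulus.

\begin{Lemma}\label{lem:drift}
If $f$ is drifting along $L_0$, then $\Sigma$ is a torus.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:sphere} the iterates of $L_0$ are non-contractible. Two of them are isotopic, so $L_0$ and $f^m(L_0)$ bound an annulus $Q_1$ for some $m\geq1$. Put $C_j=f^{jm}(L_0)$. The reflection $f^{2jm}\rho$ fixes $C_j$ pointwise and maps $C_{j-1}$ to $C_{j+1}$. Define $Q_{j+1}=f^{2jm}\rho(Q_j)$ inductively. This is an annulus bounded by $C_j$ and $C_{j+1}$ which leaves $C_j$ on the side opposite to $Q_j$.

All these annuli have the same area. So there is a first $j$ such that $Q_{j+1}\setminus C_j$ meets $Q=Q_1\cup\dots\cup Q_j$. Then $Q$ is an embedded annulus bounded by $C_0$ and $C_j$, and $Q_{j+1}$ can enter it only through $C_0$. As $C_0$ misses $\p Q_{j+1}$, it is an essential circle in the interior of $Q_{j+1}$. The part of $Q_{j+1}$ between $C_j$ and $C_0$ forms a torus together with $Q$, and this torus must be $\Sigma$.
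\end{proof}

Now let $n\geq1$, and let $a$ be an open arc in a component $L_0$ of $L$ such that
\begin{equation}\label{eq:free}
a\cap W_k=\emptyset\qquad\text{for } 0<|k|\leq n.
\end{equation}
Put $X=\bigcup_{|k|\leq n}W_k$. Near each point of $a$ the closed set $X$ coincides with $a$. Hence each side of $a$ borders a single component of $\Sigma\setminus X$. We denote these components by $P^+$ and $P^-$ and call them the {\bf cells} at $a$. Since $X$ is $\rho$-invariant, $\rho(P^+)=P^-$.

Counting intersections of loops with $L$ defines a class $[L]$ in the finite group $H^1(\Sigma;\Z/2)$. Choose $\ell\geq1$ such that $f^\ell$ acts trivially on this group.

\begin{Prop}\label{prop:small}
Suppose that $n\geq2\ell$ or that $[L]=0$. Then $P^+\neq P^-$, and the sets $P^+,f(P^+),\dots,f^n(P^+)$ are pairwise disjoint. In particular
$$
\area(P^+)\leq\frac{A}{n+1}.
$$
\end{Prop}
\begin{proof}
If $P^+=P^-$, there is a loop which crosses $a$ once and otherwise avoids $X$. This is impossible if $[L]=0$. It is also impossible if $n\geq\ell$, since the loop misses $W_\ell$ and $[W_\ell]=[L]$.

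Next suppose that $f^m(P^+)$ meets $P^+$ for some $1\leq m\leq n$. Applying the reflection $f^m\rho$, we see that $P^-$ meets $f^m(P^-)$. So there is a loop which crosses $a$ from $P^-$ to $P^+$, runs inside $P^+\cup f^m(P^+)$ to $f^m(a)$, crosses $f^m(a)$, and returns inside $f^m(P^-)\cup P^-$. These four open sets miss $W_k$ for $m-n\leq k\leq n$. By \eqref{eq:free}, the loop therefore crosses $W_0$ and $W_m$ once each and misses every other $W_k$ with $k$ in this range. This is impossible if $[L]=0$. If $n\geq 2\ell$, choose $k\in\{\ell,2\ell\}$ different from $m$. The loop misses $W_k$ although $[W_k]=[L]$, which is again a contradiction.
\end{proof}

\begin{Prop}\label{prop:disk}
Suppose that $f$ is not drifting along $L_0$. There is $n_0\geq1$, independent of $a$, such that for $n\geq n_0$ the conclusions of Proposition \ref{prop:small} hold and $P^+$ is simply connected. If $\Sigma\setminus L$ consists of two open disks, one can take $n_0=1$.
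\end{Prop}
\begin{proof}
If $\Sigma\setminus L$ consists of two open disks, they are exchanged by $\rho$, so $[L]=0$. This is the case if $\Sigma$ is a sphere. There $X$ is connected by Lemma \ref{lem:sphere}, so all components of its complement are simply connected. Assume from now on that $\Sigma$ is not a sphere, and let $c\subset P^+$ be a simple closed curve.

We first show that $c$ is contractible in $\Sigma$. This is clear for every $n$ if $\Sigma\setminus L$ consists of two disks. In general we choose $m\geq1$ as follows. If $L_0$ is a circle, we require that $f^m(L_0)$ meets $L_0$. If $L_0$ is a line, we require that $f^m$ fixes every end of $\Sigma$. Put $n_0=\max\{2\ell,2bm\}$.

Suppose that $n\geq n_0$ and that $c$ is not contractible. The curves $c_j=f^{jm}(c)$, $0\leq j\leq2b$, are pairwise disjoint by Proposition \ref{prop:small}. They also miss the curves $f^{im}(L_0)$, $0\leq i\leq 2b$. Any two consecutive ones of the latter intersect or run into a common end of $\Sigma$, so they all lie in one component $\Omega$ of $\Sigma\setminus\bigcup_j c_j$. The connected open set $f^{jm}(P^+)$ contains $c_j$, misses the other $c_i$, and meets $\Omega$ near $f^{jm}(a)$. Hence $\overline\Omega$ meets every $c_j$.

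By the definition of $b$, three of the $c_j$ are isotopic. One of these three is the common boundary of two annuli, each of which is bounded by one of the other two curves and misses the third. Then $\Omega$ lies in one of these annuli, so $\overline\Omega$ misses one of the three curves. This is a contradiction.

Thus $c$ bounds a disk $\Delta\subset\Sigma$. If $\Delta$ met $X$, it would contain a whole component of some $W_k$. This component would be a contractible circle, contrary to Lemma \ref{lem:sphere}. So every simple closed curve in $P^+$ bounds a disk in $P^+$.
\end{proof}

\section{On the area of a persistent cell}

Let $B(c)\subset\C^2$ be the closed ball of capacity $c$, that is, of radius $\sqrt{c/\pi}$. We call $B(c)\cap\R^2$ its real part. The following lemma is a standard consequence of Gromov's work \cite{Gro85}. We recall the argument, which is the one used in \cite{BC07,BiC09} to bound relative Gromov widths.

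\begin{Lemma}\label{lem:width}
Let $D\subset\C$ be a smooth closed disk, and let $e:B(c)\to\C\x\C$ be a symplectic embedding such that $e^{-1}(\p D\x\R)$ is the real part of $B(c)$. Then $c\leq2\area(D)$.
\end{Lemma}
\begin{proof}
Choose a large smooth disk $D'\subset\C$ whose boundary coincides with $\R$ near the second projection of the ball, and whose area is an integer multiple of $\area(D)$. The preimage of the Lagrangian torus $T=\p D\x\p D'$ under $e$ is still the real part.

The class of $D\x\{\mathrm{pt}\}$ has the least positive area in $\pi_2(\C^2,T)$. Holomorphic disks in this class therefore cannot bubble, and they are simple \cite{Laz11}. For the standard complex structure they are the disks $D\x\{w\}$, $w\in\p D'$. These are regular, and exactly one passes through each point of $T$. By the usual cobordism and compactness argument, a $J$-holomorphic disk in this class passes through any given point of $T$, for every compatible $J$ which is standard outside a compact set.

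Take such a $J$ which agrees on the image of $e$ with the push-forward of the standard structure, and take the disk through $e(0)$. Its part in the open ball is a proper holomorphic curve through $0$ with boundary on $\R^2$. By Schwarz reflection, its union with its complex conjugate is an analytic curve through $0$. This curve has area at least $c$ by Lelong's inequality. Hence $\area(D)\geq c/2$.
\end{proof}

The next proposition says that a cell which survives a large Hamiltonian motion of its walls cannot be small. Our sign convention is $\iota_{X_H}\om=dH$.

\begin{Prop}\label{prop:large}
Let $X_0=L$ and $X_1,\dots,X_r$, $r\geq1$, be closed subsets of $\Sigma$, with union $X$. Let $\theta_i^t$, $t\in[0,1]$, be Hamiltonian isotopies starting at the identity, generated by functions $h_{i,t}$ supported in a compact set $E$, with $h_{0,t}=0$. Put $X_i(t)=\theta_i^t(X_i)$. Let $N$ be a standard disk of area $\nu$, let $a=L\cap N$, and let $\delta>0$. Assume that for all $t$:
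\begin{itemize}
\item[(a)] $X_i(t)\cap X_j(t)\cap E=\emptyset$ for $i\neq j$;
\item[(b)] $|h_{i,t}|\geq\delta$ on $N$ for $i\geq1$;
\item[(c)] $X\not\subset E$ if $\Sigma$ is a sphere.
\end{itemize}
If $P$ is a simply connected component of $\Sigma\setminus X$ which borders exactly one side of $a$, then
$$
\min\{\nu,2\delta\}\leq2\area(P).
$$
\end{Prop}
\begin{proof}
By (b) we have $N\subset E$, so by (a) the arc $a$ misses $X_i(t)$ for $i\geq1$.

\emph{Step 1: one isotopy for all the walls.} By (a), the compact sets $\{(t,y)\mid y\in X_i(t)\cap E\}$ in $[0,1]\x\Sigma$ are pairwise disjoint. Choose cutoff functions $\chi_i$ with disjoint supports which are equal to $1$ near these sets, and put $K=\sum_i\chi_ih_i$. Then $K=h_i$ near every point $(t,y)$ with $y\in X_i(t)$, because both functions vanish near that point if $y\notin E$. Hence the isotopy $\Psi_t$ generated by $K$ agrees with $\theta^t_i$ on $X_i$. It is supported in $E$, and $K$ vanishes near $L$.

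We equip $\Sigma\x(0,1)\x\R$, with coordinates $(y,t,\tau)$, with the form $\om+dt\wedge d\tau$. The suspension
$$
\Psi(y,t,\tau)=\big(\Psi_t(y),\,t,\,\tau-K_t(\Psi_t(y))\big)
$$
is a symplectomorphism. It maps $X_i\x(0,1)\x\{0\}$ onto
$$
\Gamma_i=\{(y,t,-h_{i,t}(y))\mid y\in X_i(t),\ 0<t<1\},
$$
and it fixes $\Gamma_0=L\x(0,1)\x\{0\}$ pointwise.

\emph{Step 2: a ball.} Let $c<\min\{\nu,2\delta\}$. A closed round disk of area $c$ embeds symplectically in $N$ so that the preimage of $a$ is its real diameter. It also embeds in the rectangle $(0,1)\x(-\delta,\delta)$ so that the preimage of $\{\tau=0\}$ is its real diameter. The product of these embeddings restricts to an embedding of $B(c)$ in $N\x(0,1)\x(-\delta,\delta)$. Its image meets $\Gamma_0$ exactly in the real part, and by (b) it misses $\Gamma_i$ for $i\geq1$.

Applying $\Psi^{-1}$, we obtain an embedded ball $B\subset E\x(0,1)\x\R$ of capacity $c$. It meets $X\x\R\x\{0\}$ exactly in its real part, which lies in $a\x\R\x\{0\}$.

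\emph{Step 3: a smooth disk in the cell.} Let $Y\subset\Sigma$ be the projection of $B\cap\{\tau=0\}$. It is compact and $Y\cap X\subset a$. Since $\p P\subset X$, the set $Y\cap(P\cup a)=Y\cap\overline P$ is compact. Now $P\cup a$ is a simply connected surface whose boundary $a$ is a line, so it is diffeomorphic to a closed half-plane. A large smoothed half-disk in it is a smooth closed disk $D\subset P\cup a$ with $Y\cap\p D=Y\cap a$. Thus $B$ meets $\p D\x\R\x\{0\}$ exactly in its real part.

If $\Sigma$ is a sphere, we remove from it a point of $X\setminus E$, which lies neither in $D$ nor in the projection of $B$. In all cases the universal cover of the surface is now a plane. We lift $B$, and we lift $D$ so that the real part of $B$ lies over $\p D$. By Moser's theorem every compact subset of the universal cover embeds symplectically in $\C$. Lemma \ref{lem:width} therefore gives $c\leq2\area(D)\leq2\area(P)$.
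\end{proof}

\section{Invariant sections for reversible Reeb flows}

Fix a real contact manifold. Let $\cR$ be the space of all contact forms $\lambda$ on $M$ with $\rho^*\lambda=-\lambda$. It is an open subset of a separable Fr\'echet space. Since $\rho$ reverses time, a $\rho$-invariant trajectory meets $\Lambda$ exactly once if it is not closed, and exactly twice if it is closed. In the second case it consists of two {\bf halves}, which are exchanged by $\rho$. We call a half {\bf transverse} if the linearized flow along it does not carry $T\Lambda$ to $T\Lambda$. A transverse half persists under small changes of $\lambda\in\cR$, and so does the symmetric closed orbit containing it.

We use the following perturbations. Let $V=(-\eta,\eta)\x\Delta$ be a flow box in which $\lambda=ds+\beta$, where $\beta$ is a $1$-form on the disk $\Delta$, and suppose that $V\cap\rho(V)=\emptyset$. For a small function $G$ with compact support in $V$, the form
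$$
\lambda+G\,ds-\rho^*(G\,ds)
$$
lies in $\cR$. Its Reeb trajectories in $V$ are the graphs of the solutions of $\dot y=X_{G(s,\cdot)}(y)$. So we may
\begin{itemize}
\item[(P1)] displace the exit point of the central trajectory of $V$ in any direction, or
\item[(P2)] keep this trajectory and multiply the linearized passage through $V$ by any element of $SL_2(\R)$ near the identity.
\end{itemize}

A contact form is {\bf strongly nondegenerate} if no linearized return map of a closed orbit has a root of unity as an eigenvalue, and the stable and unstable manifolds of hyperbolic closed orbits intersect transversely. The next statement is the Kupka--Smale theorem in $\cR$. For reversible vector fields in general, see \cite{Dev76}.

\begin{Prop}\label{prop:KS}
The strongly nondegenerate forms contain a residual subset of $\cR$.
\end{Prop}
\begin{proof}
We use two standard principles. The first is parametric transversality. Suppose that an equation depending on $\lambda$ becomes transverse, at each solution of a given kind, when finitely many parameters of $\lambda$ are allowed to vary. Then for generic $\lambda$ all solutions of that kind are transverse, by Sard's theorem and second countability. The second is that transverse solutions continue smoothly with $\lambda$, and countably many local continuations cover them all. So a property which is generic along each continuation holds for all transverse solutions of a generic $\lambda$.

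\emph{Non-symmetric closed orbits.} Such a simple orbit is disjoint from its mirror image. Choose a box $V$ centered on it which it traverses once, and such that it misses $\rho(V)$. By (P1), generically $1$ is not an eigenvalue of the return map of any such orbit. By (P2), the trace of the return map is nowhere locally constant along a continuation. So it generically avoids the countably many values $2\cos(2\pi r)$, $r\in\mathbb Q$.

\emph{Symmetric closed orbits.} Choose $V$ centered at an interior point of one half, so small that this half traverses $V$ once and misses $\rho(V)$. By (P1), generically all halves are transverse. At the two endpoints of a half, choose symplectic bases of $\ker\lambda$ in which $d\rho$ is $I=\operatorname{diag}(1,-1)$, and let $T=(T_{ij})$ be the linearized flow along the half. The return map of the orbit is $IT^{-1}IT$, whose trace is $2+4T_{12}T_{21}$. By (P2) this is nowhere locally constant along a continuation, and we conclude as before.

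\emph{Connecting trajectories.} Hyperbolic closed orbits and their invariant manifolds continue smoothly, so it suffices to treat one pair of continuations $\gamma_-,\gamma_+$. Let $\gamma$ be a non-closed trajectory in $W^u(\gamma_-)\cap W^s(\gamma_+)$. Its closure is $\gamma\cup\gamma_-\cup\gamma_+$.

If $\gamma$ is not $\rho$-invariant, choose $V$ centered on $\gamma$ so that this closure meets $V$ in a single segment and misses $\rho(V)$. Just beyond $V$, the perturbation (P1) moves the sheet of $W^u(\gamma_-)$ containing $\gamma$ and leaves the sheet of $W^s(\gamma_+)$ unchanged. So generically all such intersections are transverse.

If $\gamma$ is $\rho$-invariant, then $\gamma_+=\rho(\gamma_-)$ and $\gamma$ meets $\Lambda$ at one point $p$. Choose $V$ centered on the backward trajectory of $p$, so that the closure of this backward trajectory meets $V$ in a single segment and misses $\rho(V)$. By (P1), generically $W^u(\gamma_-)$ is transverse to $\Lambda$ at all such points $p$. Since $W^s(\gamma_+)=\rho(W^u(\gamma_-))$, the two manifolds are transverse along $\gamma$ exactly when the line $T_pW^u(\gamma_-)\cap\ker\lambda$ is not an eigenline of $d\rho$. By (P2) this is an open and dense condition along each continuation of $p$.
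\end{proof}

For a link $\mathcal B$ of closed orbits, let $M_{\mathcal B}$ be the compact manifold obtained by replacing each component of $\mathcal B$ with its torus of normal rays. The Reeb vector field $R$ lifts smoothly to $M_{\mathcal B}$ and is tangent to the boundary. A {\bf $\p$-strong Birkhoff section} with boundary $\mathcal B$ lifts to a compact surface in $M_{\mathcal B}$ which is transverse to $R$, also along the boundary, and which meets every trajectory, see \cite[Section 2]{CDHR22}. Averaging a Thom form of this surface along the flow gives a smooth map
\begin{equation}\label{eq:theta}
\vartheta_0:M_{\mathcal B}\to\R/\Z\qquad\text{with}\qquad d\vartheta_0(R)>0.
\end{equation}
The following result is \cite[Theorem A]{CM22}, in the $\p$-strong form stated in \cite[Section 2]{CHR25}.

\begin{Thm}[Contreras--Mazzucchelli]\label{thm:CM}
The Reeb flow of a strongly nondegenerate contact form on a closed connected three-manifold has a $\p$-strong Birkhoff section.
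\end{Thm}

\begin{Lemma}\label{lem:section}
Suppose that $\lambda\in\cR$ has a $\p$-strong Birkhoff section, and that $x\in\Lambda$ does not lie on a closed orbit. Then $x$ lies on a connected, non-compact, $\rho$-invariant surface $\Sigma\subset M$ transverse to $R$, of finite type and finite $d\lambda$-area, whose first return map is a reversible map of $(\Sigma,d\lambda,\rho)$.
\end{Lemma}
\begin{proof}
Both $\rho$ and the map \eqref{eq:theta} lift smoothly to $M_{\mathcal B\cup\rho(\mathcal B)}$. There we put $\vartheta=\vartheta_0-\vartheta_0\circ\rho$. Since $\rho_*R=-R$, we have
$$
d\vartheta(R)>0,\qquad\vartheta\circ\rho=-\vartheta,\qquad\vartheta(x)=0.
$$
So $\vartheta^{-1}(0)$ is a compact $\rho$-invariant global cross-section of the lifted flow. Its finitely many components are permuted by the return map. Let $\Sigma$ be the interior of the component containing $x$. It is $\rho$-invariant and has a well-defined first return map. This map preserves $d\lambda$, and it is reversible because $\rho$ reverses the flow. The area of $\Sigma$ is finite since $d\lambda$ lifts smoothly, and $\Sigma$ is non-compact since its area form is exact.
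\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:closing}}

Take $n_0$ from Proposition \ref{prop:disk}, and put
$$
\kappa=\min\{\nu,2\delta\},\qquad n=\max\{n_0,\lfloor2A/\kappa\rfloor\},\qquad S=\supp H.
$$
Suppose that no $f_t$, $t\in[0,1]$, has a symmetric periodic point in $S$ of period at most $4n$. We apply Proposition \ref{prop:large} to the curves $W_k$, $|k|\leq n$, and the isotopies $\theta_k^t=f_t^kf^{-k}$. These carry $W_k$ to $W_k(t)=f_t^k(L)$.

If two paths of symplectic maps $\alpha_t,\beta_t$ are generated by $F_t,G_t$, then $\alpha_t\beta_t$ is generated by $F_t+G_t\circ\alpha_t^{-1}$. As $H$ is invariant under $\phi^t$, the path $f_t$ is generated by $H+H\circ f_t^{-1}$, and the path $f_t^{-1}$ by $-H-H\circ f_t$. So for $k\geq1$ the isotopy $\theta^t_{\pm k}$ is generated by
$$
h_{\pm k,t}=\pm\sum_{j=0}^{k-1}\big(H\circ f_t^{\mp j}+H\circ f_t^{\mp(j+1)}\big).
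$$
Since $H\geq0$, no cancellation occurs in this sum, and $|h_{\pm k,t}|\geq H\geq\delta$ on $N$. This is condition (b). All these functions are supported in the compact set
$$
E=\bigcup_{t\in[0,1]}\ \bigcup_{|j|\leq n}f_t^j(S).
$$

Let $z\in W_k(t)\cap W_l(t)$ with $k\neq l$ and $|k|,|l|\leq n$. By Lemma \ref{lem:crossing}, $z$ is a symmetric periodic point of $f_t$ of period at most $4n$. By assumption its orbit misses $S$. Every $\phi^s$ preserves $S$ and is the identity outside $S$, so all the maps $f_s$ agree on this orbit. Hence $z\notin E$, which is condition (a). If $\Sigma$ is a sphere, such a point $z$ exists for $t=0$ by Lemma \ref{lem:sphere}, and this gives (c).

The arc $a=L\cap N$ lies in $E$, so (a) implies \eqref{eq:free}. By Propositions \ref{prop:small} and \ref{prop:disk}, the cell $P^+$ at $a$ is simply connected, borders exactly one side of $a$, and has area at most $A/(n+1)$. Proposition \ref{prop:large} now gives
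$$
\kappa\leq2\area(P^+)\leq\frac{2A}{n+1}<\kappa.
$$
This contradiction proves the theorem, since $4n\leq\max\{4n_0,8A/\kappa\}$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:generic}}

Let $\Sigma$ be the interior of the surface. The reversible maps form a closed subset of the diffeomorphism group, and hence a Baire space. Call a symmetric periodic orbit {\bf transverse} if it contains a point $z\in L$ such that, for some $k\geq1$, the curves $f^k(L)$ and $L$ intersect transversely at $f^k(z)$. Such an orbit persists under small reversible perturbations.

\begin{Prop}\label{prop:dense}
Let $U\subset\Sigma$ be an open set meeting $L$. The set of reversible maps with a transverse symmetric periodic orbit meeting $U$ is open and dense.
\end{Prop}
\begin{proof}
Only density needs proof. Fix $x\in U\cap L$, and let $L_0$ be its component in $L$. We perturb a given map $f$ three times.

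\emph{Removing the drift.} Suppose that $f$ is drifting along $L_0$, so that $\Sigma$ is a torus. Orient $L_0$. For a loop $C$ homologous to $L_0$, let $\alpha(C)\in\R/A\Z$ be the area of a $2$-chain with boundary $C-L_0$. If $C$ is simple and disjoint from $L_0$, then $\alpha(C)\neq0$.

Since $f(L_0)$ is disjoint from $L_0$, we have $f_*[L_0]=\epsilon[L_0]$ with $\epsilon=\pm1$. Then $\alpha(\epsilon f(C))=\epsilon\,\alpha(C)+\sigma$ for a constant $\sigma$. If $\epsilon=-1$, then $\alpha(f^2(L_0))=0$, which is impossible. So $\epsilon=1$ and $\alpha(f^k(L_0))=k\sigma$.

Choose a closed $1$-form with integral $1$ over $L_0$, and average it to make it $\rho$-invariant. The flow $\psi^s$ of its $\om$-dual vector field satisfies $\rho\psi^s\rho=\psi^{-s}$. For the reversible map $\psi^sf\psi^s$, the constant $\sigma$ is replaced by $\sigma\pm2s$. This is a rational multiple of $A$ for arbitrarily small $s$, and then the map is not drifting along $L_0$.

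\emph{Closing.} Apply Theorem \ref{thm:closing} with a $C^\infty$-small $\rho$-invariant function $H\geq0$ which is supported in $U\cup\rho(U)$ and positive at $x$. The symmetric periodic orbit obtained meets $U$. As the proof of that theorem shows, it can be taken to pass through a point of some $W_k(t)$, so it also meets $L$.

\emph{Transversality.} Denote the new map again by $f$. Let $z\in L$ lie on this orbit, and let $k\geq1$ be minimal with $f^k(z)\in L$. Suppose that $Df^k(T_zL)$ is tangent to $L$. Take a $\rho$-invariant Hamiltonian, supported near $z$ and away from the rest of the orbit, whose flow $\phi^s$ fixes $z$ and satisfies
$$
D\phi^s(z)=\begin{pmatrix}1&0\\ s&1\end{pmatrix}
$$
in a symplectic basis in which $d\rho=\operatorname{diag}(1,-1)$. The orbit is also an orbit of $\phi^sf\phi^s$.

If $f^k(z)\neq z$, the derivative $Df^k(z)$ is replaced by $Df^k(z)D\phi^s(z)$, and the tangency disappears for $s\neq0$. If $f^k(z)=z$, then $Df^k(z)$ is upper triangular with diagonal entries $\mu,\mu^{-1}$. It is replaced by $D\phi^s(z)Df^k(z)D\phi^s(z)$, whose lower left entry is $s(\mu+\mu^{-1})+O(s^2)$. Again the tangency disappears for small $s\neq0$.
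\end{proof}

The same argument applies to $L'=\Fix\rho'$, where $\rho'=f\rho$. Indeed, $f$ is reversible with respect to $\rho'$, and has the same symmetric orbits for $\rho$ and for $\rho'$. Each perturbation above then has the form $\phi f\phi$, with $\phi$ near the identity and $\rho'\phi\rho'=\phi^{-1}$. It is conjugate by $\phi$ to $\phi^2f$, which is reversible with respect to $\rho$ because $\phi^2f\rho=\phi\rho'\phi^{-1}$ is an involution.

Nearby involutions are conjugate by a diffeomorphism near the identity \cite{Pal61}, so $L'$ depends continuously on $f$ in the $C^1$ sense. Thus the maps for which $L'$ meets $U$ form an open set $\mathcal A_U$. The maps with a symmetric periodic orbit meeting $U$ contain an open and dense subset of $\mathcal A_U$. Adding the complement of $\overline{\mathcal A_U}$ to this subset gives an open and dense set of reversible maps.

Now intersect these sets, and those of Proposition \ref{prop:dense}, over a countable base of open sets $U\subset\Sigma$. For $f$ in the resulting residual set, the closure of the set of symmetric periodic points contains $L\cup L'$. It is $f$-invariant, so it contains all the symmetry lines
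$$
\Fix(f^{2j}\rho)=f^j(L),\qquad\Fix(f^{2j+1}\rho)=f^j(L').
$$
Points of these lines on the boundary of the surface are limits of interior ones, so they are included. The opposite inclusion holds for every reversible map.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:reeb}}

We first carry Theorem \ref{thm:closing} over to flows.

\begin{Prop}\label{prop:flow}
Suppose that $\lambda\in\cR$ has a $\p$-strong Birkhoff section, and let $U$ be an open set meeting $\Lambda$. There are forms in $\cR$, arbitrarily $C^\infty$-close to $\lambda$ and equal to $\lambda$ outside $U$, which have a symmetric closed orbit meeting $U$.
\end{Prop}
\begin{proof}
Let $x\in U\cap\Lambda$. If $x$ lies on a closed orbit, this orbit is symmetric and we are done. Otherwise let $\Sigma$ and its return map $f$ be given by Lemma \ref{lem:section}. As $\Sigma$ is not a torus, $f$ is not drifting.

Flowing a small $\rho$-invariant neighborhood $\Delta\subset\Sigma$ of $x$ gives a flow box $(-\eta,\eta)\x\Delta\subset U$ which meets $\Sigma$ only at $s=0$. In this box
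$$
\lambda=ds+\lambda|_\Delta,\qquad\rho(s,y)=(-s,\rho(y)).
$$
Let $g\geq0$ be an even function with compact support in $(-\eta,\eta)$ and $\int_0^\eta g=1$. Let $H\geq0$ be a $C^\infty$-small $\rho$-invariant function with compact support in $\Delta$ and $H(x)>0$. The forms
$$
\lambda_t=\lambda+t\,g(s)H(y)\,ds,\qquad t\in[0,1],
$$
lie in $\cR$. In the box their Reeb vector fields are positive multiples of $\p_s+t\,g(s)X_H$. So the return map of $\lambda_t$ on $\Sigma$ is the map $f_t$ of \eqref{eq:ft}. By Theorem \ref{thm:closing}, some $f_t$ has a symmetric periodic point in $\supp H$. It lies on a symmetric closed orbit of $\lambda_t$.
\end{proof}

For an open set $U$ meeting $\Lambda$, let $\cG_U\subset\cR$ be the set of forms having a symmetric closed orbit which meets $U$ and has a transverse half. This set is open. It is also dense. Indeed, by Proposition \ref{prop:KS} and Theorem \ref{thm:CM}, every form in $\cR$ can be approximated by one with a $\p$-strong Birkhoff section. Proposition \ref{prop:flow} then creates a symmetric closed orbit through $U$, and (P2) makes a half of it transverse.

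It remains to return to the given contact structure. Let $h$ be $\rho$-invariant, let $U'$ be an open set meeting $\Lambda$ with $\overline{U'}\subset U$, and let $\lambda'\in\cG_{U'}$ be close to $e^h\lambda$. Apply Gray's theorem to the linear path from $e^h\lambda$ to $\lambda'$. Gray's vector field is uniquely determined by the path, so it is $\rho$-invariant. We obtain a diffeomorphism $\psi$ near the identity which commutes with $\rho$ and satisfies $\psi^*\lambda'=e^{h'}\lambda$, where $h'$ is $\rho$-invariant and close to $h$. Then $e^{h'}\lambda\in\cG_U$.

So the $\rho$-invariant functions $h$ with $e^h\lambda\in\cG_U$ form an open and dense set. Intersect these sets over all members $U$ of a countable base which meet $\Lambda$. For $h$ in the intersection, the closure of the union of the symmetric closed orbits contains $\Lambda$. Being invariant under the flow, it contains every trajectory through $\Lambda$.\hfill$\square$

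\end{document}
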